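\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ubd}{\overline{\dim}_B}

\begin{document}
\title[Sturm Hamiltonians at every coupling]{The fractal dimensions of the spectrum of Sturm Hamiltonians at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma_{\alpha,V}$ be the spectrum of the Sturm Hamiltonian with irrational frequency $\alpha=[0;a_1,a_2,\dots]$ and coupling $V$. For $V\ge24$, Liu, Qu and Wen identified its Hausdorff and upper box dimensions with the lower and upper pre-dimensions. We prove both formulas for every $V>0$ and every irrational $\alpha$. The two dimensions equal $1$ exactly when the lower, respectively upper, limit of $(a_1\cdots a_k)^{1/k}$ is infinite. They are locally Lipschitz in $V$ and at least $1/(1+2V)$. As a consequence we prove Bellissard's conjecture: at every coupling, the dimension of the spectrum is the same for almost all frequencies.
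\end{abstract}
\maketitle

\section{Introduction}

For a frequency $\alpha\in[0,1]$ and a coupling $V$, consider the operator on $\ell^2(\Z)$
$$
(H_{\alpha,V}\psi)_n=\psi_{n-1}+\psi_{n+1}+v_n\psi_n,\qquad v_n=V\chi_{[1-\alpha,1)}(n\alpha \bmod 1).
$$
When $\alpha=[0;a_1,a_2,\dots]$ is irrational, this is the Sturm Hamiltonian, and we write $\Sigma=\Sigma_{\alpha,V}$ for its spectrum. Since $\Sigma_{\alpha,-V}=-\Sigma_{\alpha,V}$, we take $V>0$. Bellissard, Iochum, Scoppola and Testard \cite{BIST} proved that $\Sigma$ is a Cantor set of Lebesgue measure zero. Our subject is its fractal dimensions.

For the golden mean, the hyperbolicity of the trace map settles the question at all couplings; see Cantat \cite{C} and Damanik, Gorodetski and Yessen \cite{DGY}. In this case Damanik and Gorodetski \cite{DG11} showed that $1-\dim_H\Sigma$ is comparable to $V$ as $V\to0$.

For general frequencies the theory starts from Raymond's covering of $\Sigma$ for $V>4$ \cite{R}. Let $p_k/q_k$ be the convergents of $\alpha$. The spectrum $\sigma_k$ of the periodic operator $H_{p_k/q_k,V}$ consists of $q_k$ bands. For large $k$ define $s_k$, and then the \emph{pre-dimensions}, by
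$$
\sum_{B\text{ band of }\sigma_k}|B|^{s_k}=1,\qquad s_*=\liminf_{k\to\infty}s_k,\qquad s^*=\limsup_{k\to\infty}s_k .
$$
For $V>4$ these agree with the pre-dimensions of \cite{LPW,LQW}, as we check in Section~\ref{dim}. Put
$$
K_*=\liminf_{k\to\infty}(a_1\cdots a_k)^{1/k},\qquad K^*=\limsup_{k\to\infty}(a_1\cdots a_k)^{1/k}.
$$
Liu and Wen \cite{LW} proved for $V\ge20$ that $\dim_H\Sigma=1$ if and only if $K_*=\infty$. Liu, Peyri\`ere and Wen \cite{LPW} obtained $\dim_H\Sigma\le s_*$ and $\ubd\Sigma\ge s^*$ at large coupling. Equality was proved by Fan, Liu and Wen \cite{FLW} for bounded $(a_k)$, and by Liu, Qu and Wen \cite{LQW} for all $\alpha$ and $V\ge24$.

Bellissard conjectured that, for each $V>0$, $\dim_H\Sigma_{\alpha,V}$ is constant for Lebesgue almost every $\alpha$. Using \cite{LQW}, Damanik and Gorodetski \cite{DG15} proved this for $V\ge24$. In the same range, Cao and Qu \cite{CQ} showed that the Hausdorff and box dimensions coincide almost surely.

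Less is known for smaller $V$. Band, Beckus and Loewy \cite{BBL1,BBL2} extended the combinatorics of Raymond's bands to all couplings. Luna \cite{Lu} proved that $\dim_H\Sigma\to1$ as $V\to0$ when $\alpha$ is of bounded type. The recent preprint \cite{X1} proves a version of Bellissard's conjecture at all couplings for frequencies of bounded type, which form a Lebesgue null set. An invariant cone field for the Sturmian trace maps is constructed in \cite{X2}.

We remove the restriction on the coupling, with no condition on the frequency.

\begin{theo}\label{main}
Let $V>0$ and let $\alpha\in(0,1)$ be irrational. Then
\begin{equation}\label{formula}
\dim_H\Sigma_{\alpha,V}=s_*,\qquad \ubd\Sigma_{\alpha,V}=\dim_P\Sigma_{\alpha,V}=s^*,
\end{equation}
and the same holds for $\Sigma_{\alpha,V}\cap J$ whenever $J$ is an open interval meeting $\Sigma_{\alpha,V}$. Moreover there is $C>1$, depending only on $V$, such that
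\begin{equation}\label{dich}
\frac{C^{-1}}{\log (2K_*)}\le 1-s_*\le\frac{C}{\log (2K_*)},\qquad
\frac{C^{-1}}{\log (2K^*)}\le 1-s^*\le\frac{C}{\log (2K^*)} .
\end{equation}
Here $1/\infty=0$. In particular, $\dim_H\Sigma=1$ if and only if $K_*=\infty$, and $\ubd\Sigma=1$ if and only if $K^*=\infty$.
\end{theo}

\begin{theo}\label{weak}
For all $V>0$ and all irrational $\alpha$, we have $\dim_H\Sigma_{\alpha,V}\ge 1/(1+2V)$.
\end{theo}

\begin{theo}\label{lip}
On each compact subinterval of $(0,\infty)$, the pre-dimensions $s_*$ and $s^*$ are Lipschitz functions of $V$, with a constant independent of $\alpha$.
\end{theo}

Let $G[0;a_1,a_2,\dots]=[0;a_2,a_3,\dots]$ be the Gauss map.

\begin{theo}\label{ae}
Let $\nu$ be an ergodic $G$-invariant probability measure on the irrationals of $(0,1)$. There are a set $\mathcal A$ with $\nu(\mathcal A)=1$ and a function $D_\nu:(0,\infty)\to(0,1]$ such that
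$$
\dim_H\Sigma_{\alpha,V}=\dim_B\Sigma_{\alpha,V}=D_\nu(V)\qquad\text{for all }\alpha\in\mathcal A\text{ and all }V>0.
$$
We have $D_\nu(V)<1$ if and only if $\int\log a_1\,d\nu<\infty$.
\end{theo}

\begin{rem}
1) Taking for $\nu$ the Gauss measure, Theorem~\ref{ae} proves Bellissard's conjecture, with an almost sure dimension in $(0,1)$.

2) By Theorem~\ref{weak}, the dimension tends to $1$ as $V\to0$ uniformly over all irrational frequencies. The order $O(V)$ of the error cannot be improved, by \cite{DG11}.

3) We do not determine the lower box dimension when $s_*<s^*$. The analyticity of $D_\nu$ for the Gauss measure, suggested in \cite{CQ}, also remains open.
\end{rem}

Let us compare the method with that of \cite{FLW,LQW}. As pointed out in \cite{CQ}, there are two obstacles at small coupling: bounded variation and covariation were available only for large $V$, and bands of the same order may overlap.

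In \cite{FLW,LQW} one follows the traces along a ladder of nested bands, and a large $V$ is needed to absorb the error terms in their recursion. We keep the ladders, but write the $i$-th trace as $\pm2\cos\theta_i$. The recursion becomes an exact system
$$
n_i\theta_i-\kappa_i\varphi(\theta_i,2\cos\theta_{i-1})+\varphi(\theta_i,2\cos\theta_{i+1})=j_i\pi
$$
with an explicit function $\varphi$. The main observation, Lemma~\ref{key}, is that at each solution the diagonal entries of its Jacobian are at least $2$. The two other entries in each row have modulus at most $2/\sqrt{4+V^2}<1$. This gives contraction for every $V>0$, uniformly in the partial quotients. Deducing hyperbolicity from such a tridiagonal system is an idea familiar from Frenkel--Kontorova models \cite{AMB}.

The overlaps turn out to cost only a logarithmic factor in the mass distribution principle. An application of H\"older's inequality replaces the truncation used in \cite{LQW}. Theorem~\ref{weak} has a separate source, a bound for the Lyapunov exponent in a gap in terms of the gap label.

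Section~\ref{coding} describes the coding, and Section~\ref{tools} states the estimates we need. Theorems~\ref{main}--\ref{ae} are deduced from them in Sections~\ref{dim}--\ref{weaksec}. The statements of Sections~\ref{coding} and~\ref{tools} are proved in Sections~\ref{ladders}--\ref{sums}, which do not depend on Sections~\ref{dim}--\ref{weaksec}.

\section{The structure and coding of the spectrum}\label{coding}

Put $e_k=(p_k,q_k)$, so that $e_{-1}=(1,0)$, $e_0=(0,1)$ and $e_{k+1}=a_{k+1}e_k+e_{k-1}$. A primitive vector $r=(p,q)\in\Z^2$ is the vector of exponent sums of a primitive element of the free group on two generators, and this element is unique up to conjugacy. Substitute
$$
\begin{pmatrix}1&-V\\0&1\end{pmatrix},\qquad \begin{pmatrix}E&-1\\1&0\end{pmatrix}
$$
for the two generators and call the trace $t_r(E)$. We use the following standard facts \cite{BIST,R,BBBRT}, valid for all $V>0$.

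\begin{itemize}
\item[(A)] $t_{(1,0)}=2$, $t_{(p,1)}=E-pV$ and $t_{-r}=t_r$. If $\det(r,r')=\pm1$, then $t_{r+r'}+t_{r-r'}=t_rt_{r'}$.
\item[(B)] If $0\le p\le q$, then $t_r$ is the discriminant of $H_{p/q,V}$. It is monic of degree $q$, with simple real zeros. The spectrum $\sigma(r)=t_r^{-1}[-2,2]$ consists of $q$ disjoint bands, each mapped monotonically onto $[-2,2]$. Each bounded gap contains one critical point of $t_r$.
\item[(C)] With $\sigma_k=\sigma(e_k)$, we have $\Sigma=\bigcap_k(\sigma_k\cup\sigma_{k+1})$, and this set has Lebesgue measure zero.
\end{itemize}

A \emph{letter} is a triple of integers $(n,\kappa,j)$ with $n\ge2$, $\kappa=\pm1$ and $1\le j\le n-1$. A \emph{string} $u$ is a finite, possibly empty, sequence of letters, and $|u|$ is its length. For each integer $a\ge1$ we join three \emph{types} $I,II,III$ by edges labelled with strings:
$$
\begin{array}{ccccc}
I\to II& II\to I& II\to III& III\to I& III\to III\\[2pt]\hline\\[-10pt]
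(2,-1,1)^{a-1}&(a+2,-1,j)&(a+1,-1,j)&(a+1,1,j)&(a,1,j).
\end{array}
$$
The first column is a single edge, labelled by $a-1$ copies of one letter. The other columns have one edge for each admissible $j$, that is, $a+1$, $a$, $a$ and $a-1$ edges.

A \emph{word of order $k$} is an initial type, $I$ or $III$, followed by $k$ consecutive edges, the $i$-th being taken with $a=a_i$. Let $\Omega_k$ be the set of these words. The type of a word is the type at which it ends. We write $w'\succeq w$ if $w'$ extends $w$. A word of order $k$ has at most $3a_{k+1}$ extensions of order $k+1$, and every word has an extension of type $II$. Apart from the labels, this is the coding of \cite{LQW}.

For $w\in\Omega_k$, let $u(w)=(n_i,\kappa_i,j_i)_{i=1}^m$ be the concatenation of its labels. Two edges $I\to II$ are never consecutive, so $m\ge(k-1)/2$. Define
$$
r_0=(1,0),\qquad r_1=\begin{cases}(1,1)&\text{for initial type }I,\\ (0,1)&\text{for initial type }III,\end{cases}\qquad r_{i+1}=n_ir_i+\kappa_ir_{i-1},
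$$
and put $r(w)=r_{m+1}$. This sequence corresponds to the modified ladder of \cite{FLW}. Induction on $k$ gives
\begin{equation}\label{last}
(r_m,r_{m+1})=\begin{cases}(e_{k-1},\,e_k+e_{k-1})&\text{if $w$ has type }I,\\ (e_k-e_{k-1},\,e_k)&\text{if $w$ has type }II,\\ (e_{k-1},\,e_k)&\text{if $w$ has type }III.\end{cases}
\end{equation}

\begin{prop}\label{struct}
For every $V>0$ one can assign to each word $w$ a band $B_w$ of $\sigma(r(w))$ so that the following hold.
\begin{itemize}
\item[(a)] If $w'\succeq w$, then $B_{w'}\subset B_w$. The bands of order $0$ are $[V-2,V+2]$ and $[-2,2]$.
\item[(b)] The words of types $II$ and $III$ in $\Omega_k$ correspond bijectively to the bands of $\sigma_k$, and distinct words of type $I$ have distinct bands. Each point lies in $B_w$ for at most two $w\in\Omega_k$, and $\#\Omega_k\le3q_k$.
\item[(c)] The sets $X_k=\bigcup_{w\in\Omega_k}B_w$ decrease to $\Sigma$.
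\end{itemize}
For $V>4$, the $B_w$ are the spectral generating bands of \cite{R,LQW}.
\end{prop}

This combinatorial structure is due to \cite{R} for $V>4$ and to \cite{BBL1,BBL2} for all $V$. We reprove it in Section~\ref{ladders}, because we need the parametrization of the bands that our proof provides.

\section{Variation, covariation and partition sums}\label{tools}

We write $f\lesssim g$ if $f\le Cg$ with $C$ depending only on $V$, and $f\sim g$ if $f\lesssim g\lesssim f$. In particular these constants never depend on $\alpha$. Put
$$
\lambda=\frac{2}{\sqrt{4+V^2}}<1.
$$

\begin{theo}[Bounded variation and covariation]\label{dist}
For every $V>0$ there are weights $\ell(u)=\ell_V(u)>0$, defined for all strings and equal to $1$ for the empty string, such that:
\begin{itemize}
\item[(a)] $|t'_{r(w)}(E)|^{-1}\sim|B_w|\sim\ell(u(w))$ for every word $w$ and every $E\in B_w$;
\item[(b)] $\ell(uu')\sim\ell(u)\ell(u')$;
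\item[(c)] $\ell(u)\le\lambda^{|u|}$, and $\ell(n,\kappa,j)\sim n^{-1}\sin^2(j\pi/n)$ for a single letter;
\item[(d)] for each compact interval $\mathcal V\subset(0,\infty)$ there is $C$ such that
$$
|\log\ell_V(u)-\log\ell_{\tilde V}(u)|\le C(1+|u|\,|V-\tilde V|)\qquad(V,\tilde V\in\mathcal V).
$$
\end{itemize}
\end{theo}

In particular,
\begin{equation}\label{small}
|B_w|\lesssim\lambda^{k/2}\qquad(w\in\Omega_k).
\end{equation}
Define $b_k(s)=b_k(\alpha,s)=\sum_{w\in\Omega_k}|B_w|^s$. This sum depends on $\alpha$ only through $a_1,\dots,a_k$.

\begin{theo}[Partition sums]\label{part}
Uniformly in $s\in[0,1]$ and $0\le k\le N$, we have:
\begin{itemize}
\item[(a)] $b_k(s)\sim\sum_{B\text{ band of }\sigma_k}|B|^s$;
\item[(b)] $b_{k+1}(s)\sim a_{k+1}^{1-s}\,b_k(s)$;
\item[(c)] $b_N(\alpha,s)\sim b_k(\alpha,s)\,b_{N-k}(G^k\alpha,s)$;
\item[(d)] for $w\in\Omega_k$,
$$
\frac1{b_N(s)}\sum_{w'\in\Omega_N,\ w'\succeq w}|B_{w'}|^s\lesssim\frac{|B_w|^s}{b_k(s)},
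$$
and the two sides are comparable if $w$ has type $II$.
\end{itemize}
\end{theo}

\begin{prop}[Decay of the measure]\label{decay}
There is $\gamma=\gamma(V)\in(0,1)$ such that $b_k(1)\lesssim\gamma^k$ for all $\alpha$ and $k$.
\end{prop}

\section{Dimension formulas}\label{dim}

By \eqref{small}, for $s<s'$ we have
\begin{equation}\label{slope}
b_k(s')\le(C\lambda^{k/2})^{s'-s}\,b_k(s),
\end{equation}
and the same holds for the sums over the bands of $\sigma_k$. Proposition~\ref{decay} gives $s_k<1$ for large $k$. With Theorem~\ref{part}(a) we obtain, for $s\in[0,1]$,
\begin{equation}\label{crit}
\begin{aligned}
s<s_*&\ \Rightarrow\ \lim_k b_k(s)=\infty,\qquad& s>s_*&\ \Rightarrow\ \liminf_k b_k(s)=0,\\
s<s^*&\ \Rightarrow\ \limsup_k b_k(s)=\infty,& s>s^*&\ \Rightarrow\ \sum_k b_k(s)<\infty.
\end{aligned}
\end{equation}
The lower and upper limits of the roots of $b_k(s)=1$ satisfy the same implications. Hence they equal $s_*$ and $s^*$, and our definition agrees with that of \cite{LQW}.

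Let $\Omega_\infty$ be the compact space of infinite words, and let $[w]$ be the cylinder of $w$. Let $\Pi(\omega)$ be the unique point common to the bands of all prefixes of $\omega$. By Proposition~\ref{struct}(c) and compactness, $\Pi$ maps $\Omega_\infty$ onto $\Sigma$. Fix an open interval $J$ meeting $\Sigma$, and a word $w_0$ of type $II$ with $B_{w_0}\subset J$.

\subsection{The Hausdorff dimension}
The coverings $\{B_w\}_{w\in\Omega_k}$ and \eqref{crit} give $\dim_H\Sigma\le s_*$.

For the converse let $0<s<s_*$, so that $\inf_kb_k(s)>0$. For each $N$ choose a probability measure on $\Omega_\infty$ giving mass $|B_w|^s/b_N(s)$ to $[w]$ for every $w\in\Omega_N$. Let $\mu$ be a weak limit point of these measures. Theorem~\ref{part}(d) gives
$$
\mu[w]\lesssim |B_w|^s/b_k(s)\quad(w\in\Omega_k),\qquad \mu[w_0]>0 .
$$

Let $U$ be a closed interval with $0<|U|<1$. For $\omega\in\Pi^{-1}U$, let $w\in\Omega_k$ be the longest prefix with $|B_w|\ge|U|$, and let $w'$ be the next prefix. By \eqref{small}, $k\lesssim1+\log(1/|U|)$. The band $B_w$ contains an endpoint of $U$, so for each $k$ there are at most four possibilities for $w$.

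For a given $w$ there are at most $3a_{k+1}$ possibilities for $w'$. Their bands meet $U$ and are shorter than $U$, so their total length is at most $6|U|$ by Proposition~\ref{struct}(b). H\"older's inequality and Theorem~\ref{part}(b) give
$$
\sum_{w'}\mu[w']\lesssim\frac{(3a_{k+1})^{1-s}(6|U|)^s}{b_{k+1}(s)}\lesssim\frac{|U|^s}{b_k(s)} .
$$
Summing over $w$ and $k$, we get
$$
\mu(\Pi^{-1}U)\le C'|U|^s\bigl(1+\log(1/|U|)\bigr)
$$
with $C'$ independent of $U$. The mass distribution principle, applied to the image of $\mu|_{[w_0]}$, gives $\dim_H(\Sigma\cap J)\ge s$. Hence $\dim_H(\Sigma\cap J)=s_*$.

\subsection{The upper box and packing dimensions}
For the upper bound we may assume $s^*<1$. Let $s^*<s<1$ and $0<\delta<1$. Each point of $\Sigma$ lies in some $B_{w'}$, where $w'\in\Omega_{k+1}$ extends $w\in\Omega_k$ and $|B_{w'}|<\delta\le|B_w|$. For a given $w$, these bands can be covered by
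$$
\min\{3a_{k+1},\,2|B_w|/\delta\}\le3a_{k+1}^{1-s}(|B_w|/\delta)^s
$$
intervals of length $\delta$. By Theorem~\ref{part}(b), the total number of intervals is $\lesssim\delta^{-s}\sum_kb_{k+1}(s)$. This series converges by \eqref{crit}, so $\ubd\Sigma\le s^*$.

For the lower bound suppose that $\ubd(\Sigma\cap J)<s'<s<1$. Consider the words $w'\in\Omega_N$ with $w'\succeq w_0$ and $2^{-i-1}<|B_{w'}|\le2^{-i}$. Their bands all meet $\Sigma\cap J$, and an interval of length $2^{-i}$ meets at most $12$ of them. So there are $O(2^{is'})$ such words, uniformly in $N$. Summing over $i\ge-2$ shows that
$$
\sup_N\sum_{w'\in\Omega_N,\ w'\succeq w_0}|B_{w'}|^s<\infty.
$$
By Theorem~\ref{part}(d), $b_N(s)$ is bounded, and so $s\ge s^*$. Thus $\ubd(\Sigma\cap J)=s^*$.

If all nonempty relatively open subsets of a compact set have the same upper box dimension, this number is its packing dimension \cite[Chapter 3]{Fa}. Applying this to the closure of $\Sigma\cap J'$, where $J'$ is an open interval meeting $\Sigma$ and $\overline{J'}\subset J$, gives $\dim_P(\Sigma\cap J)=s^*$. This proves \eqref{formula} and its local form. \qed

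\section{Proof of \eqref{dich} and of Theorems \ref{lip} and \ref{ae}}

\begin{proof}[Proof of \eqref{dich}]
Theorem~\ref{part}(b) gives $b_k(s)\ge C^{-k}(a_1\cdots a_k)^{1-s}$ for some $C=C(V)>1$. If $0\le s<1$ and $(1-s)\log K_*>\log C$, then $b_k(s)\to\infty$, so $s\le s_*$. Thus $s_*=1$ if $K_*=\infty$. Otherwise $(1-s_*)\log K_*\le\log C$, and therefore $(1-s_*)\log(2K_*)\le\log(2C)$.

In the other direction, $q_k\le2^ka_1\cdots a_k$. H\"older's inequality and Proposition~\ref{decay} give
$$
b_k(s)\le b_k(1)^s(3q_k)^{1-s}\lesssim\gamma^{ks}(2^ka_1\cdots a_k)^{1-s}.
$$
If $s\log(1/\gamma)>(1-s)\log(2K_*)$, then $\liminf b_k(s)=0$, so $s\ge s_*$. Hence
$$
1-s_*\ge\frac{\log(1/\gamma)}{\log(1/\gamma)+\log(2K_*)}\gtrsim\frac1{\log(2K_*)} .
$$
The same argument with upper limits treats $s^*$ and $K^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}]
Let $V,\tilde V$ lie in a compact interval $\mathcal V\subset(0,\infty)$. Theorem~\ref{dist}(c) bounds $|u|$ by a multiple of $\log(1/\ell_V(u))$. Then Theorem~\ref{dist}(d) gives
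$$
\ell_{\tilde V}(u)\le C\,\ell_V(u)^{1-\eta},\qquad \eta=C|V-\tilde V|,
$$
with $C$ depending only on $\mathcal V$. Suppose $\eta\le1/2$. By Theorem~\ref{dist}(a), the sum $b_k(s/(1-\eta))$ at coupling $\tilde V$ is at most a constant times the sum $b_k(s)$ at coupling $V$. By \eqref{crit},
$$
s_*(\tilde V)\le s_*(V)/(1-\eta)\le s_*(V)+2\eta,
$$
and likewise for $s^*$. Exchanging $V$ and $\tilde V$, and subdividing $\mathcal V$ if necessary, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ae}]
If $\int\log a_1\,d\nu=\infty$, then $K_*=\infty$ almost everywhere, and Theorem~\ref{main} gives $D_\nu\equiv1$. Otherwise $K^*<\infty$ almost everywhere, and we use Kingman's theorem as in \cite{CQ}.

By Theorem~\ref{part}(b),(c), the sequence $\log b_k(\cdot,s)+C$ is subadditive over $G$ for a suitable $C$, and its first term is integrable. So there is a set $\mathcal A$ of full measure on which $K^*<\infty$ and on which, for all rational $s\in[0,1]$ and rational $V>0$, the sequence $k^{-1}\log b_k(\alpha,s)$ tends to a constant $P(s,V)$. If $P(s,V)>0$, then $s\le s_*$. If $P(s,V)\le0$, then $s^*\le s$ by \eqref{slope} and \eqref{crit}.

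Hence for rational $V$ the numbers $s_*$ and $s^*$ are equal and do not depend on $\alpha\in\mathcal A$. Theorem~\ref{lip} extends this to all $V>0$. Now apply Theorem~\ref{main}. The common value is positive by Theorem~\ref{weak}, which is proved next.
\end{proof}

\section{Proof of Theorem \ref{weak}}\label{weaksec}

Let $0<p<q$ be coprime and put $t=t_{(p,q)}$. For $E$ in a bounded gap of $H_{p/q,V}$, write $|t(E)|=2\cosh(qh)$ with $h>0$. Let $i\in\{1,\dots,q-1\}$ be the number of bands to the right of $E$. By oscillation theory \cite[Chapters 4 and 7]{T}, a real Floquet solution at energy $E$ has $i$ nodes per period. A \emph{label} of the gap is an integer $m$ with $mp\equiv i\pmod q$ and $|m|\le q/2$. It is nonzero, and different gaps have different labels.

\begin{lem}\label{gap}
In a gap with label $m$ we have $h\le V/|m|$.
\end{lem}

\begin{proof}
If $\sinh(qh)\le V$, then $h\le V/q$ and we are done. Assume $\sinh(qh)>V$.

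\emph{Step 1: a second translation.} Let $\psi^\pm$ be real Floquet solutions with multipliers of modulus $e^{\pm qh}$. Form the row vectors $f_n=(\psi_n^+,\psi_n^-)$, choosing the sign of $\psi^-$ so that the constant $\det(f_n,f_{n+1})$ is positive. Let $Y_n$ be the matrix with rows $f_{n+1},f_n$. Then
$$
Y_n=A_nY_{n-1},\quad A_n=\begin{pmatrix}E-v_n&-1\\1&0\end{pmatrix},\qquad Y_{n+q}=\pm Y_n\Delta^q,\quad\Delta=\begin{pmatrix}e^h&0\\0&e^{-h}\end{pmatrix}.
$$
Choose $0<q'<q$ with $q'p\equiv1\pmod q$, and put $n_0=-q'$. From the definition of the potential, $v_{n+q'}=v_n$ unless $n\equiv n_0-1$ or $n\equiv n_0\pmod q$. At these two sites the shift by $q'$ exchanges the values $0$ and $V$.

Hence $Q_n=Y_n^{-1}Y_{n+q'}\in SL_2(\R)$ equals a constant matrix $Q$ for $n_0\le n\le n_0+q-2$. Reading both rows, we get
\begin{equation}\label{shift}
f_{n+q'}=f_nQ\qquad\text{for }n\in\mathcal N:=\{n_0,\dots,n_0+q-1\}.
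\end{equation}
Moreover $Q_{n_0-2}=\Delta^qQ\Delta^{-q}$. The matrix $Q_{n_0}Q_{n_0-2}^{-1}$ is conjugate to $(A_{n_0}A_{n_0-1})^{-1}A_{n_0-1}A_{n_0}$, whose trace is $2+V^2$. Writing $Q\Delta^{-q'}=\left(\begin{smallmatrix}\mathsf a&\mathsf b\\ \mathsf c&\mathsf d\end{smallmatrix}\right)$, we find
$$
2+V^2=\tr(Q\Delta^qQ^{-1}\Delta^{-q})=2-4\,\mathsf b\mathsf c\,\sinh^2(qh).
$$
So $-1/4<\mathsf b\mathsf c<0$ and $\mathsf a\mathsf d>3/4$. We assume $|\mathsf a|\ge\sqrt3/2$. The case $|\mathsf d|\ge\sqrt3/2$ is the same, with upper and lower triangular factors exchanged below.

Put $g_n=f_n\Delta^{-n}$. Then $g_{n+q}=\pm g_n$, and $g_{n+q'}=g_nT_n$ for $n\in\mathcal N$, where
$$
T_n=\Delta^nQ\Delta^{-q'-n}=\begin{pmatrix}1&0\\ \mathsf c_n/\mathsf a&1\end{pmatrix}\begin{pmatrix}\mathsf a&0\\0&1/\mathsf a\end{pmatrix}\begin{pmatrix}1&\mathsf b_n/\mathsf a\\0&1\end{pmatrix}
$$
with $\mathsf b_n=\mathsf be^{2hn}$ and $\mathsf c_n=\mathsf ce^{-2hn}$. The product of $\sum_{\mathcal N}|\mathsf b_n|$ and $\sum_{\mathcal N}|\mathsf c_n|$ is $|\mathsf b\mathsf c|\sinh^2(qh)/\sinh^2h$. After multiplying $\psi^+$ by a positive constant, we may therefore assume
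\begin{equation}\label{bc}
\sum_{n\in\mathcal N}|\mathsf b_n|=\sum_{n\in\mathcal N}|\mathsf c_n|=\frac V{2\sinh h}.
\end{equation}

\emph{Step 2: counting turns.} Diagonal and unipotent matrices in $SL_2(\R)$ act on the arguments of row vectors modulo $\pi$. Lift each such action to the increasing homeomorphism of $\R$ that has fixed points. Let $\hat\Delta$ be the lift of $\Delta$, and let $\hat T_n$ be the composite of the lifts of the three factors of $T_n$. Then $\hat T_n=\hat\Delta^{-n}\circ\hat T_0\circ\hat\Delta^n$, and $\hat Q=\hat\Delta^{q'}\circ\hat T_0$ lifts $Q$.

Choose arguments $\xi_n$ of $f_n$ with $0<\xi_{n+1}-\xi_n<\pi$. Both $\xi_{n+q'}$ and $\hat Q(\xi_n)$ have increments in $(0,\pi)$. So by \eqref{shift} their difference is a constant $l\pi$ on $\mathcal N$, with $l\in\Z$. The arguments $\vartheta_n=\hat\Delta^{-n}(\xi_n)$ of $g_n$ therefore satisfy
$$
\vartheta_{n+q'}=\hat T_n(\vartheta_n)+l\pi\quad(n\in\mathcal N),\qquad \vartheta_{n+q}=\vartheta_n+i\pi .
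$$
The last identity holds because $g_{n+q}=\pm g_n$, the map $\hat\Delta$ preserves each quadrant, and the crossings of $\pi/2+\pi\Z$ are the nodes of $\psi^+$.

Let $\Psi$ be a primitive of the indicator function of $(0,\pi/2)+\pi\Z$, or of its complement. It is $1$-Lipschitz, and $\Psi(x+\pi)=\Psi(x)+\pi/2$. Telescoping gives
$$
\sum_{n\in\mathcal N}\bigl(\Psi(\hat T_n\vartheta_n)-\Psi(\vartheta_n)\bigr)=\frac\pi2\,m',\qquad m'=q'i-lq .
$$
The diagonal factor of $T_n$ does not depend on $n$. It preserves each quadrant and moves points in opposite directions in adjacent quadrants. So it never increases $\Psi$ for one of our two choices, and never decreases $\Psi$ for the other. The unipotent factors move an argument by at most $|\mathsf c_n/\mathsf a|$ and $|\mathsf b_n/\mathsf a|$. By \eqref{bc},
$$
|m'|\le\frac2\pi\cdot\frac2{\sqrt3}\cdot\frac V{\sinh h}\le\frac Vh .
$$
Finally $m'p\equiv i\pmod q$, so $|m|\le|m'|$.
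\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
Take $(p,q)=e_k$ with $k\ge2$. We average $\log|t'|$ over the zeros of $t$ and express the result through the critical values, as in Manning's formula for polynomial Julia sets \cite{Ma}. Let $E_1,\dots,E_q$ be the zeros and $c_1,\dots,c_{q-1}$ the critical points of $t$, and write $|t(c_j)|=2\cosh(qh_j)$. Lemma~\ref{gap} gives $\sum_jh_j\le2V(1+\log q)$. Since $t$ is monic,
$$
\prod_i|t'(E_i)|=q^q\prod_j|t(c_j)|\le\bigl(2e^{2V}q^{1+2V}\bigr)^q .
$$
By Theorem~\ref{dist}(a) and the inequality of arithmetic and geometric means,
$$
b_k(s)\gtrsim\sum_i|t'(E_i)|^{-s}\gtrsim q_k^{\,1-s(1+2V)}\qquad(0\le s\le1).
$$
Hence $s_*\ge1/(1+2V)$, and \eqref{formula} completes the proof.
\end{proof}

\section{Ladders and the angle equations}\label{ladders}

For $\theta\in[0,\pi]$ and $y\in[-2,2]$ put
$$
W(\theta,y)=\sqrt{V^2+(4-y^2)\sin^2\theta},\qquad\rho(\theta)=W(\theta,0),
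$$
$$
\varphi(\theta,y)=\arcsin\frac{y\sin\theta}{\rho(\theta)}=\int_0^y\frac{\sin\theta}{W(\theta,x)}\,dx .
$$
These functions are smooth in $(\theta,y,V)$, and $\varphi$ is odd in $y$. We have
\begin{equation}\label{trig}
\rho\sin\varphi=y\sin\theta,\qquad\rho\cos\varphi=W,\qquad|\varphi|<\pi/2 .
\end{equation}

\begin{lem}\label{key}
Let $(n,\kappa,j)$ be a letter and let $y_\pm\in[-2,2]$. The equation
$$
F(\theta):=n\theta-\kappa\varphi(\theta,y_-)+\varphi(\theta,y_+)=j\pi
$$
has exactly one solution in $[0,\pi]$. It lies in $(0,\pi)$, and $F'(\theta)\ge2$ there.
\end{lem}

\begin{proof}
Since $F(0)=0$ and $F(\pi)=n\pi$, solutions exist and are interior. It suffices to prove $F'\ge2$ at every solution, as this also gives uniqueness. The substitution $(\theta,j,y_\pm)\mapsto(\pi-\theta,n-j,-y_\pm)$ preserves the equation and the value of $F'$. So we may assume $\theta\le\pi/2$.

Write
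$$
F(\theta)=n\theta-R(\theta),\qquad R(\theta)=\int_{y_+}^{\kappa y_-}g(\theta,x)\,dx,\qquad g=\frac{\sin\theta}W .
$$
We have $\partial_\theta g=V^2\cos\theta/W^3$. Since $\theta\cos\theta\le\sin\theta$ and $V\le W$, it follows that $0\le\theta\,\partial_\theta g\le g$.

If $\kappa y_-\le y_+$, then $R'\le0$, so $F'\ge n\ge2$. Otherwise $\theta R'\le R$, so
$$
\theta F'(\theta)\ge F(\theta)=j\pi\ge\pi\ge2\theta.\qedhere
$$
\end{proof}

Write $y_\pm=2\cos\theta_\pm$ with $\theta_\pm\in[0,\pi]$, and denote the solution by $\Theta(\theta_-,\theta_+,V)$. Implicit differentiation and Lemma~\ref{key} give
\begin{equation}\label{partials}
\begin{gathered}
\Bigl|\frac{\partial\Theta}{\partial\theta_\pm}\Bigr|=\frac1{F'(\Theta)}\cdot\frac{2\sin\Theta\sin\theta_\pm}{\sqrt{V^2+4\sin^2\Theta\sin^2\theta_\pm}}\le\min\Bigl\{\frac\lambda2,\frac{\sin\Theta}V\Bigr\},\\
\Bigl|\frac{\partial\Theta}{\partial V}\Bigr|\le\frac{2\sin\Theta}{V^2}.
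\end{gathered}
\end{equation}

Given a string $u=(n_i,\kappa_i,j_i)_{i=1}^m$ and boundary values $y_0,y_{m+1}\in[-2,2]$, consider the system
\begin{equation}\label{system}
n_i\theta_i-\kappa_i\varphi(\theta_i,y_{i-1})+\varphi(\theta_i,y_{i+1})=j_i\pi\qquad(1\le i\le m),
\end{equation}
where $y_i=2\cos\theta_i$ and $\theta_i\in[0,\pi]$ for $0\le i\le m+1$. Let $F_i'$ be the derivative in $\theta_i$ of the $i$-th left side, and put
$$
W_i=\sqrt{V^2+4\sin^2\theta_i\sin^2\theta_{i+1}},\qquad\beta_i=\frac{2\sin\theta_i\sin\theta_{i+1}}{W_i}\le\lambda .
$$
Note that $W_i=W(\theta_i,y_{i+1})=W(\theta_{i+1},y_i)$.

\begin{lem}\label{solve}
The system \eqref{system} has a unique solution, which depends smoothly on $(y_0,y_{m+1},V)$. Moreover
\begin{equation}\label{product}
\frac{\partial y_1}{\partial y_{m+1}}=D_u(y_0,y_{m+1}):=\prod_{i=1}^m\frac{2\sin^2\theta_i}{W_iP_i}>0,
\end{equation}
where $P_1=F_1'$ and $P_i=F_i'+\kappa_i\beta_{i-1}^2/P_{i-1}$. All the $P_i$ are at least $1$.
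\end{lem}

\begin{proof}
By \eqref{partials}, the system is the fixed point equation of a $\lambda$-contraction of $[0,\pi]^m$ in the maximum norm. Its Jacobian is strictly diagonally dominant, so the implicit function theorem applies. Since $F_i'\ge2$, induction gives $P_i\ge2-\lambda^2\ge1$.

Differentiate \eqref{system} in $y_{m+1}$ and use $\dot y_i=-2\sin\theta_i\,\dot\theta_i$. This yields
$$
F_i'\,\dot y_i+\kappa_i\frac{2\sin^2\theta_i}{W_{i-1}}\,\dot y_{i-1}=\frac{2\sin^2\theta_i}{W_i}\,\dot y_{i+1},\qquad\dot y_0=0 .
$$
By induction, $\dot y_i=2\sin^2\theta_i\,(W_iP_i)^{-1}\dot y_{i+1}$.
\end{proof}

Now let $w$ be a word, with string $u(w)$ and vectors $r_0,\dots,r_{m+1}$, and write $r_1=(p,1)$. Solve \eqref{system} with $y_0=2$ and $y_{m+1}=y$. Define
$$
\Phi_w(y)=y_1+pV,\qquad B_w=\Phi_w([-2,2]).
$$
For $m=0$ this means $\Phi_w(y)=y+pV$. By \eqref{product}, $\Phi_w$ is strictly increasing. Define signs by $\epsilon_0=\epsilon_1=1$ and $\epsilon_{i+1}=\kappa_i(-1)^{j_i}\epsilon_i^{n_i}\epsilon_{i-1}$.

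\begin{lem}\label{traces}
At $E=\Phi_w(y)$ we have, for $1\le i\le m+1$,
\begin{equation}\label{t1}
\epsilon_{i-1}t_{r_{i-1}}=y_{i-1},\quad \epsilon_it_{r_i}=y_i,\quad\epsilon_{i-1}\epsilon_i\,t_{r_i\pm r_{i-1}}=\tfrac12y_{i-1}y_i\mp W_{i-1}.
\end{equation}
If $0<\theta_i<\pi$, then for all $n\ge0$ and $\kappa=\pm1$,
\begin{equation}\label{t2}
\epsilon_i^n\epsilon_{i-1}\,t_{nr_i+\kappa r_{i-1}}=-\kappa\,\rho(\theta_i)\,\frac{\sin\bigl(n\theta_i-\kappa\varphi(\theta_i,y_{i-1})\bigr)}{\sin\theta_i}.
\end{equation}
\end{lem}

\begin{proof}
For $i=1$, \eqref{t1} follows from (A), since $W_0=V$. Suppose that \eqref{t1} holds for some $i$. Then \eqref{t2} holds for $n=0,1$ by \eqref{trig}. Both sides of \eqref{t2} satisfy $x_{n+1}=y_ix_n-x_{n-1}$, so \eqref{t2} holds for all $n$.

If $i\le m$, take $\kappa=\kappa_i$ and $n=n_i+\delta$ with $\delta\in\{0,\pm1\}$. By \eqref{system}, the right side of \eqref{t2} equals
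$$
\kappa_i(-1)^{j_i}\rho(\theta_i)\,\frac{\sin\bigl(\varphi(\theta_i,y_{i+1})-\delta\theta_i\bigr)}{\sin\theta_i}.
$$
By \eqref{trig}, this is $\kappa_i(-1)^{j_i}y_{i+1}$ for $\delta=0$, and $\kappa_i(-1)^{j_i}(\frac12y_iy_{i+1}\mp W_i)$ for $\delta=\pm1$. That is \eqref{t1} for $i+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{struct}]
By \eqref{t1}, $t_{r(w)}(\Phi_w(y))=\epsilon_{m+1}y$. So $B_w$ is a band of $\sigma(r(w))$. If $w'\succeq w$, a solution of \eqref{system} for $w'$ restricts to a solution for $w$ with the same $y_1$. This proves (a).

Next suppose $V>4$. We show that the bands of a given order are pairwise disjoint. This is clear for order $0$, and a word of type $I$ has only one extension by one edge. So let $w$ have type $II$ or $III$, and let $w'\ne w''$ extend it by letters $(n',\kappa,j')$ and $(n'',\kappa,j'')$, with $n''\in\{n',n'+1\}$. Suppose $E\in B_{w'}\cap B_{w''}$. Since $\Phi_w$ is injective, the two solutions restrict to the same solution for $w$.

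If $n''=n'$, the last equations of the two systems and $|\varphi|<\pi/2$ force $j'=j''$, a contradiction. If $n''=n'+1$, then $r(w'')=r(w')+r(w)$. Applying \eqref{t1} to $w'$ gives $|t_{r(w'')}(E)|\ge V-2>2$, again a contradiction.

Now let $V>0$ be arbitrary. The point $\Phi_w(0)$ is a zero of $t_{r(w)}$ and depends continuously on $V$. These zeros are real and simple for every $V$. Hence the rank of $B_w$ among the bands of $\sigma(r(w))$ does not depend on $V$. It follows that distinct words of the same order with the same $r(w)$ have distinct bands for every $V>0$.

Let $N_k^T$ count the words of type $T$ in $\Omega_k$. Induction gives
$$
N_k^{II}+N_k^{III}=q_k,\qquad N_k^I+N_k^{II}=q_k+q_{k-1}.
$$
Together with \eqref{last} and (B), this proves (b).

By \eqref{t1}, $B_w\subset\sigma(r_m)$ for $m\ge1$. So a band of type $I$ and order $k\ge1$ lies in $\sigma_{k-1}$. Consequently
$$
\sigma_k\cup\sigma_{k+1}\subset X_k\subset\sigma_{k-1}\cup\sigma_k,
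$$
and (C) gives (c). Finally, by \eqref{last}, the inclusions $B_w\subset\sigma(r_m)$ are those which define the three types of spectral generating bands in \cite{LQW}, and the numbers of bands agree.
\end{proof}

\section{Bounded variation and covariation}

We prove Theorem~\ref{dist} with $\ell(u)=D_u(0,0)$. Fix a compact interval $\mathcal V\subset(0,\infty)$. In the next lemma $\lambda$ stands for its maximum over $\mathcal V$, and constants depend only on $\mathcal V$.

\begin{lem}\label{compare}
Let $D_u$ and $\tilde D_u$ be the products \eqref{product} for the same string $u$, for couplings $V,\tilde V\in\mathcal V$, and for arbitrary boundary values. Then
$$
|\log D_u-\log\tilde D_u|\le C(1+|u|\,|V-\tilde V|).
$$
\end{lem}

\begin{proof}
Put $m=|u|$, $\eta=|V-\tilde V|$ and $\delta_i=|\theta_i-\tilde\theta_i|\le\pi$. By \eqref{partials},
$$
\delta_i\le\tfrac\lambda2(\delta_{i-1}+\delta_{i+1})+C\eta\qquad(1\le i\le m).
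$$
Iterating gives $\delta_i\le\pi\lambda^{\min\{i,\,m+1-i\}}+C\eta/(1-\lambda)$. So the numbers $\zeta_i=\delta_{i-1}+\delta_i+\delta_{i+1}+\eta$ satisfy
$$
\sum_{i=1}^m\zeta_i\le C(1+m\eta).
$$

We compare the factors of \eqref{product}. By \eqref{partials}, $\log\sin\Theta$ has bounded partial derivatives, uniformly in the letter. Hence
$$
|\log\sin\theta_i-\log\sin\tilde\theta_i|\le C\zeta_i,
$$
however close $\theta_i$ is to $0$ or $\pi$. The quantities $\log W_i$, $\beta_{i-1}^2$ and $F_i'-n_i$ are smooth functions of $(\theta_{i-1},\theta_i,\theta_{i+1},V)\in[0,\pi]^3\times\mathcal V$, and they depend on the letter only through $\kappa_i$. So each of them changes by at most $C\zeta_i$. Since $P_i,\tilde P_i\ge1$, we get $|P_1-\tilde P_1|\le C\zeta_1$ and
$$
|P_i-\tilde P_i|\le C\zeta_i+\lambda^2|P_{i-1}-\tilde P_{i-1}| .
$$
Therefore $\sum_i|\log P_i-\log\tilde P_i|\le\sum_i|P_i-\tilde P_i|\le C(1+m\eta)$. Adding these bounds proves the lemma.
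\end{proof}

\begin{proof}[Proof of Theorem \ref{dist}]
Part (d) is a case of Lemma~\ref{compare}. With $\tilde V=V$, the lemma gives $D_u(y,y')\sim\ell(u)$ for all $y,y'$. Since $|t'_{r(w)}(\Phi_w(y))|^{-1}=\Phi_w'(y)=D_{u(w)}(2,y)$, part (a) follows.

For (b), we may assume that $u$ and $u'$ are nonempty. Solve \eqref{system} for $uu'$ with boundary values $0$, and put $m=|u|$. The first $m$ factors of \eqref{product} form $D_u(0,y_{m+1})$. The others form $D_{u'}(y_m,0)$, except that they contain $P_{m+i}$ in place of the numbers $\hat P_i$ belonging to $u'$. We have $|P_{m+1}-\hat P_1|\le\lambda^2$, and the recursion gives $|P_{m+i}-\hat P_i|\le\lambda^{2i}$. Thus $\prod_iP_{m+i}/\hat P_i\sim1$, which proves (b).

For (c), the boundary value $y_{m+1}=0$ means $\sin\theta_{m+1}=1$. So
$$
\ell(u)=\sin\theta_1\prod_{i=1}^m\frac{\beta_i}{P_i}\le\lambda^m .
$$
For a single letter with boundary values $0$, we have $\theta_1=j\pi/n$, $P_1=n$ and $V\le W_1\le V+2$. This gives the second assertion.
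\end{proof}

\section{Partition sums and the measure of the approximants}\label{sums}

The next lemma adapts the bookkeeping of types in \cite[Section 9]{LQW}. We apply it both forwards and backwards.

\begin{lem}\label{rec}
Let $s\in[0,1]$, let $c_k\ge1$ be integers, and put $A_k=c_k^{1-s}$. Suppose that $x_k,y_k,z_k\ge0$ satisfy $x_0\sim y_0+z_0$ and, for $k\ge1$,
$$
x_k\sim A_k(y_{k-1}+z_{k-1}),\quad z_k\sim A_k(y_{k-1}+\mathbf 1_{c_k\ge2}\,z_{k-1}),\quad y_k\lesssim x_{k-1},
$$
with $y_k\sim x_{k-1}$ when $c_k=1$. Put $S_k=x_k+y_k+z_k$. Then $x_k\sim y_k+z_k\sim S_k$. For $k\ge1$ we also have $S_k\sim A_kS_{k-1}$, and
$$
y_k\sim S_k\ \text{ if }c_k=1,\qquad z_k\sim S_k\ \text{ if }c_k\ge2 .
$$
\end{lem}

\begin{proof}
Clearly $z_k\lesssim x_k$ for all $k$. Let $k\ge1$. If $c_k\ge2$, then $x_k\sim z_k$. If $c_k=1$, then
$$
x_k\sim y_{k-1}+z_{k-1}\lesssim y_{k-1}+x_{k-1}\sim z_k+y_k.
$$
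So $x_k\lesssim y_k+z_k$ for all $k\ge0$. It follows that $y_k\lesssim x_{k-1}\lesssim y_{k-1}+z_{k-1}\lesssim x_k$. Hence $x_k\sim y_k+z_k\sim S_k$, and the other assertions follow from the hypotheses. Each step uses the hypotheses a bounded number of times, so the constants do not depend on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{part}]
By Theorem~\ref{dist}(c) and $\sum_{j=1}^{n-1}\sin^2(j\pi/n)=n/2$,
$$
\sum_{j=1}^{n-1}\ell(n,\kappa,j)^s\sim n^{1-s}\qquad(n\ge2,\ 0\le s\le1).
$$
The edge $I\to II$ has weight at most $1$, and weight $1$ when $a=1$. Let $b_k^T$ be the part of $b_k=b_k(s)$ coming from words of type $T$. By Theorem~\ref{dist}(a),(b), Lemma~\ref{rec} applies to $(x_k,y_k,z_k)=(b_k^I,b_k^{II},b_k^{III})$ with $c_k=a_k$. This proves (a) and (b). It also gives
\begin{equation}\label{fw}
b_k^I\sim b_k,\qquad b_k^{II}\sim b_k\ \text{ if }a_k=1,\qquad b_k^{III}\sim b_k\ \text{ if }a_k\ge2 .
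\end{equation}

Fix $N$. Let $Z_k^T$ be the sum of $\ell(u)^s$ over all paths of edges leading from type $T$ at order $k$ to order $N$, where $u$ is the string of the path. Thus $Z_N^T=1$. Put $Z_k=\sum_TZ_k^T$. Splitting off the first edge, we get, with $a=a_{k+1}$,
$$
Z_k^{II}\sim a^{1-s}(Z_{k+1}^I+Z_{k+1}^{III}),\quad Z_k^{III}\sim a^{1-s}(Z_{k+1}^I+\mathbf 1_{a\ge2}Z_{k+1}^{III}),\quad Z_k^I\lesssim Z_{k+1}^{II},
$$
with $Z_k^I=Z_{k+1}^{II}$ if $a=1$. So Lemma~\ref{rec} applies to $(Z^{II},Z^I,Z^{III})$ with the order of the indices reversed. We obtain $Z_k^{II}\sim Z_k^I+Z_k^{III}\sim Z_k$ and, for $k<N$,
\begin{equation}\label{bw}
Z_k^I\sim Z_k\ \text{ if }a_{k+1}=1,\qquad Z_k^{III}\sim Z_k\ \text{ if }a_{k+1}\ge2 .
\end{equation}

For $w\in\Omega_k$ of type $T$, Theorem~\ref{dist} gives
\begin{equation}\label{desc}
\sum_{w'\in\Omega_N,\ w'\succeq w}|B_{w'}|^s\sim|B_w|^sZ_k^T .
\end{equation}
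Hence $b_N\sim\sum_Tb_k^TZ_k^T\le b_kZ_k$. For $0<k<N$, take $T=II$ if $a_k=1$, take $T=I$ if $a_{k+1}=1$, and take $T=III$ if neither holds. By \eqref{fw} and \eqref{bw}, this one term is comparable to $b_kZ_k$. So
$$
b_N\sim b_kZ_k,
$$
and this is immediate for $k=0$ and $k=N$. Now (d) follows from \eqref{desc} and $Z_k^{II}\sim Z_k$. Part (c) follows from $Z_k\sim Z_k^I+Z_k^{III}\sim b_{N-k}(G^k\alpha,s)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
By Proposition~\ref{struct}(b), $|X_k|\le b_k(1)\le2|X_k|$. We treat large and small partial quotients separately.

\medskip
\noindent\textbf{Claim 1.} There are $A\ge2$ and $c\in(0,1/2]$, depending only on $V$, such that $|X_{k+1}|\le(1-c)|X_k|$ whenever $a_{k+1}\ge A$.

\noindent$\lhd$ Let $w\in\Omega_k$ have type $II$ or $III$. Put $\theta_*=V/(2V+12)$, and let $E=\Phi_w(2\cos\theta)$ with $0<\theta\le\theta_*$. We have $X_{k+1}\subset\sigma(e_{k+1})\cup\sigma(e_{k+1}+e_k)$. By \eqref{last}, these two vectors are $nr_{m+1}+\kappa r_m$ for $n=n_0$ and $n=n_0+1$, where $n_0\in\{a_{k+1},a_{k+1}+1\}$.

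If $E\in X_{k+1}$, then \eqref{t2} gives $|\sin(n\theta-\kappa\varphi)|\le2\theta/V$ for one of these two $n$, where $\varphi=\varphi(\theta,y_m)$. Also $|\varphi|\le\pi\theta/V$. Hence
$$
|\sin n_0\theta|\le\theta+(2+\pi)\theta/V\le1/2 .
$$
If $n_0$ is large in terms of $V$, this inequality fails on a subset of $[\theta_*/2,\theta_*]$ of measure at least $\theta_*/4$. Since $\Phi_w'\sim|B_w|$, we get $|B_w\setminus X_{k+1}|\gtrsim|B_w|$. These bands $B_w$ are disjoint, and their total length is comparable to $|X_k|$ by Theorem~\ref{part}(a). \hfill$\rhd$

\medskip
\noindent\textbf{Claim 2.} There is $L$, depending only on $V$, such that $|X_{k+L}|\le\frac12|X_k|$ whenever $a_{k+1},\dots,a_{k+L}<A$.

\noindent$\lhd$ The frequencies $\alpha'$ whose partial quotients are all less than $A$ form a compact set. On it, the functions $\alpha'\mapsto|X_L(\alpha')|$ are locally constant. By (C) and Proposition~\ref{struct}(c), they decrease to $0$ as $L\to\infty$. By Dini's theorem the convergence is uniform. Since $b_L(G^k\alpha,1)$ depends only on $a_{k+1},\dots,a_{k+L}$, the claim follows from Theorem~\ref{part}(c). \hfill$\rhd$

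\medskip
The sets $X_k$ decrease, so the two claims give $|X_{k+L}|\le(1-c)|X_k|$ for every $k$. We may take $\gamma=(1-c)^{1/L}$.
\end{proof}

\end{document}
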